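\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bz}{\bar z}

\begin{document}

\title[Conformally compact Einstein 5-manifolds]{The optimal Yamabe threshold for conformally compact Einstein $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a conformally compact Einstein $5$-manifold has bounded geometry, with bounds that depend only on $Y_0$, whenever the Yamabe constant of its conformal infinity is at least $Y_0>16\pi$. Nothing is assumed about the topology, the Weyl energy or the derivatives of the boundary metric. The statement fails for $Y_0=16\pi$. We also bound the Betti numbers of Einstein manifolds whose volume ratio stays above $1/2$ in dimension $5$, or above $2/3$ in dimension $6$.
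\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the curvature estimate}

Let $X^n$ be the interior of a compact manifold with boundary $\partial X$. A metric $g^+$ on $X$ is called conformally compact Einstein (CCE) if
$$
\Ric[g^+]=-(n-1)g^+
$$
and if $x^2g^+$ extends to a $C^3$ metric on $\overline X$ for a defining function $x$ of the boundary. The conformal class $[\hat g]$ induced on $\partial X$ is the conformal infinity. We take it to be smooth, and we write
$$
Y(\partial X,[\hat g])=\inf_{h\in[\hat g]}\Vol(h)^{-\frac{n-3}{n-1}}\int_{\partial X}R_h\,dv_h
$$
for its Yamabe constant. For the round $4$-sphere this is $8\sqrt6\,\pi$.

Any attempt to construct CCE metrics by a continuity method needs an a priori bound for their curvature. Li-Qing-Shi \cite{LQS} proved that the curvature is pinched near $-1$ when the Yamabe constant is close enough to that of the sphere. Compactness and uniqueness in this perturbative range were obtained by Chang-Ge-Qing \cite{CGQ} for $n=4$ and by Chang-Ge-Jin-Qing \cite{CGJQ} in higher dimensions. These results leave the following question: how large must the Yamabe constant be in order to control the curvature of every filling?

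For $n=4$ a blow-up limit is an ALE space, so its volume ratio is at most $1/2$ (see \cite{CN,HM}). On the $4$-ball such limits can be excluded by topology; see \cite{CGQ} and the recent works \cite{CG,Lo,MWYZ}. For $n=5$ a blow-up limit may be asymptotic to the cone over a positive Einstein $4$-manifold, and these are not classified. Our main result answers the question in this dimension.

\begin{theo}\label{main}
For every $Y_0>16\pi$ there is a constant $C=C(Y_0)$ such that every CCE $5$-manifold $(X,g^+)$ with $Y(\partial X,[\hat g])\ge Y_0$ satisfies
$$
\sup_X|Rm[g^+]|\le C\qquad\text{and}\qquad \operatorname{inj}(X,g^+)\ge C^{-1}.
$$
In particular these manifolds are precompact in the pointed $C^\infty$ Cheeger-Gromov topology.
\end{theo}

The number $16\pi$ is the Yamabe constant of the Einstein product $\Sp^2\times\Sp^2$, and it is the exact threshold.

\begin{theo}\label{sharp}
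There are CCE metrics $g_i^+$ on $\R^3\times\Sp^2$ with $Y(\partial X,[\hat g_i])\ge16\pi$ and $\sup|Rm[g_i^+]|\to\infty$.
\end{theo}

The metrics in Theorem \ref{sharp} are those of B\"ohm \cite{Bo}. Their degeneration has been studied in the physics literature \cite{AUW,KNP}. We only verify the properties that are claimed here.

\subsection{Statement of the topological estimate}

Cheeger-Naber \cite{CN} proved that noncollapsed Einstein $4$-manifolds of bounded diameter have finitely many diffeomorphism types. In dimensions $5$ and $6$ we obtain the following. We write $\omega_n$ for the volume of the unit ball of $\R^n$.

\begin{theo}\label{betti}
Let $n=5$ and $\theta>1/2$, or $n=6$ and $\theta>2/3$. Suppose that $(X^n,g)$ is complete, that $\Ric=\lambda g$ with $|\lambda|\le n-1$, and that
\begin{equation}\label{ratio}
\Vol B(x,r)\ge\theta\,\omega_nr^n\qquad\text{for all }x\in X,\ r\le r_0.
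\end{equation}
Then, for any coefficient field, the rank of $H_*(B(x,R))\to H_*(B(x,R+1))$ is at most $C(\theta,r_0,R)$.
\end{theo}

By volume comparison, this bounds the Betti numbers of closed Einstein manifolds with $\lambda=n-1$ and $\Vol\ge\theta\Vol(\Sp^n)$. By Lemma \ref{LQS} below, it also bounds the local topology of CCE $5$-manifolds with Yamabe constant at least $Y_0>8\sqrt3\,\pi$. In that range the curvature need not be bounded.

Both estimates are proved by blow-up. The cross sections of the limiting cones are handled by the next statement, which we prove in Sections \ref{sec:weyl} and \ref{sec:curv}.

\begin{prop}\label{links}
Let $(M^4,g)$ be closed and connected, with $\Ric=3g$ and $\Vol(M)\ge\frac23\Vol(\Sp^4)$. Then $(M,g)$ is one of the symmetric spaces $\Sp^4$, $\CP^2$, $\Sp^2\times\Sp^2$.
\end{prop}

When $\min(b^+,b^-)\le1$ this follows from the gap theorems of Gursky \cite{Gu} and Gursky-LeBrun \cite{GL}. In general one needs a lower bound for $\int|W^+|^2$ that grows linearly with $b^+$ and has a large enough slope. For this we use the matrix potential that Yan \cite{Ya} introduced to show that Eguchi-Hanson is the only Ricci-flat ALE $4$-manifold with group $\mathbb Z_2$. The idea of improving the resulting estimate by a Codazzi identity and by weighted divergences is also his. His estimate is for Ricci-flat ALE metrics, and its main term is a flux at infinity. We derive the identities for closed Einstein manifolds and choose weights for which the algebra can be checked by hand. The only result we quote from \cite{Ya} is the existence of the potential.

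\begin{rema}
Let us say what is not proved.
\begin{itemize}
\item Theorem \ref{main} concerns $g^+$. We make no claim about the compactified metrics near $\partial X$.
\item Theorem \ref{betti} is a partial result on the finiteness problem in dimensions $5$ and $6$. It does not cover small $\theta$, and it bounds homology rather than diffeomorphism types.
\end{itemize}
\end{rema}

The paper is arranged as follows. Section \ref{sec:prelim} collects the results we quote. Section \ref{sec:weyl} contains the main technical step, the estimate of the Weyl energy. In Section \ref{sec:curv} we prove Proposition \ref{links} and Theorem \ref{main}. Theorems \ref{sharp} and \ref{betti} are proved in Sections \ref{sec:sharp} and \ref{sec:betti}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Volume comparison}

As in \cite{CGQ}, collapsing in the blow-up is ruled out by the following inequality.

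\begin{lemm}[Li-Qing-Shi \cite{LQS}]\label{LQS}
Let $(X^n,g^+)$ be CCE with $Y(\partial X,[\hat g])>0$. Then for all $p\in X$ and $r>0$,
$$
\frac{\Vol B(p,r)}{\Vol B_{\mathbb H^n}(r)}\ge\left(\frac{Y(\partial X,[\hat g])}{Y(\Sp^{n-1})}\right)^{\frac{n-1}2}.
$$
\end{lemm}

For $n=5$ the right side is $Y^2/(384\pi^2)$. It equals $2/3$ at $Y=16\pi$ and $1/2$ at $Y=8\sqrt3\,\pi$.

\subsection{Einstein 4-manifolds}

Let $(M^4,g)$ be closed, connected and oriented, with $\Ric=3g$. We view $W^\pm$ as endomorphisms of $\Lambda^\pm$ with the Hilbert-Schmidt norm. Since $b_1=0$, the Gauss-Bonnet and signature formulas read
$$
8\pi^2(2+b^++b^-)=\int(|W^+|^2+|W^-|^2+6),
$$
$$
12\pi^2(b^+-b^-)=\int(|W^+|^2-|W^-|^2).
$$
Hence
\begin{equation}\label{GB}
\int|W^+|^2=\pi^2(8+10b^+-2b^-)-3\Vol(M).
\end{equation}
By Obata's theorem $g$ is a Yamabe minimizer (see \cite{LP}), that is,
\begin{equation}\label{Sob}
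\int(|\nabla u|^2+2u^2)\ge2\Vol(M)^{1/2}\Big(\int u^4\Big)^{1/2}.
\end{equation}

\begin{lemm}[Gursky-LeBrun \cite{GL}; Hitchin, see \cite{Be}]\label{gap}
If $W^+\not\equiv0$, then $\int|W^+|^2\ge6\Vol(M)$, with equality only if $\nabla W^+=0$. If $W^+\equiv0$, then $M$ is isometric to $\Sp^4$ or $\CP^2$.
\end{lemm}

\begin{lemm}[Yan {\cite[Lemma 2.2]{Ya}}]\label{yan}
Let $M$ be a closed connected Riemannian manifold and let $a_0>0$. Let $G$ be a smooth field of positive semidefinite symmetric $k\times k$ matrices with $\int_MG$ positive definite. Then there is a positive definite symmetric $C^{3,\alpha}$ solution $H$ of
$$
\Delta H-\tfrac12\sum_i(\nabla_iH)H^{-1}(\nabla_iH)-a_0H=-G.
$$
\end{lemm}

The solution is smooth by elliptic regularity.

\subsection{Limit spaces}\label{sub:limits}

Consider sequences of complete Einstein $n$-manifolds whose Einstein constants tend to $0$ and which satisfy \eqref{ratio} with $r_0\to\infty$. Let $\mathcal L(n,\theta)$ be the class of their pointed Gromov-Hausdorff limits. This class is closed under rescaling, change of base point and pointed limits. We use the following facts.
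\begin{enumerate}[(i)]
\item Volumes converge, and the Bishop-Gromov inequality and the splitting theorem hold in the limit. If the volume ratio at a point $y$ is independent of the radius, the space is a metric cone with vertex $y$. All tangent cones, including those at infinity, are metric cones \cite{CC}.
\item Near a point with tangent cone $\R^n$, the limit is a smooth Ricci-flat manifold and the convergence is smooth \cite{An,CC}.
\item The remaining points form a set of codimension at least $4$ \cite{CN}.
\end{enumerate}

\section{Harmonic forms and the Weyl energy}\label{sec:weyl}

In this section $(M^4,g)$ is closed, connected and oriented, $\Ric=3g$, $W=W^+$ and $k=b^+(M)$. Our goal is the following estimate.

\begin{prop}\label{energy}
If $k\ge2$, then $\displaystyle\int|W|^2>\tfrac32(3k+1)\Vol(M)$.
\end{prop}

\subsection{Notation}

Repeated tangent indices $i,j,\mu,\nu,\lambda$ are summed in an orthonormal frame. The indices $p,q,r$ run from $1$ to $3$. All norms are Hilbert-Schmidt norms.

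A basis of the harmonic self-dual forms defines a bundle map $V:E=M\times\R^k\to\Lambda^+$. Let $G$ be the pointwise Gram matrix of this basis, and let $H$ be given by Lemma \ref{yan} with $a_0=4$. \emph{From now on $E$ carries the metric $H$}, and adjoints and norms refer to it. Put
$$
L_i=\tfrac12H^{-1}\nabla_iH,\qquad D=\nabla+L,
$$
where $\nabla$ is trivial on $E$. Each $L_i$ is a symmetric endomorphism of $E$, and $D$ is a metric connection. Separating the symmetric and skew parts of the curvature of the flat connection $D-L$, we see that $B_{ij}=D_iL_j$ is symmetric in $i,j$, and that $D$ has curvature
$$
F_{ij}=-[L_i,L_j].
$$
Set
$$
Q_{ij}=\tfrac12(L_iL_j+L_jL_i),\qquad B_0=B_{ii},\qquad Q_0=Q_{ii},
$$
$$
A_{ij}=B_{ij}-Q_{ij}-\tfrac14(B_0-Q_0)\delta_{ij},
$$
$$
T=V^*V,\qquad S=VV^*,\qquad s=\tr S,\qquad Z_i=\nabla_iV,\qquad U_i=VL_i.
$$
Then $D_iV=Z_i-U_i$. Since $H^{-1}\Delta H=2B_0+4Q_0$, the equation for $H$ becomes
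\begin{equation}\label{Heq}
B_0+Q_0=2-\tfrac12T.
\end{equation}

At a given point, choose an orthonormal basis $\omega_1,\omega_2,\omega_3$ of $\Lambda^+$ in which $S$ is diagonal, with eigenvalues $t_p\ge0$. The trace-free part $S^\circ$ has eigenvalues $d_p=t_p-s/3\in[-s/3,2s/3]$. With $\sigma=\sum_{p<q}t_pt_q$ we have
\begin{equation}\label{shape}
|T|=|S|,\qquad |S^\circ|^2=\tfrac23(|S|^2-\sigma),\qquad s^2=|S|^2+2\sigma.
\end{equation}
The $J_p=\sqrt2\,\omega_p$ are anticommuting complex structures. Let $\bar J_q$ be such a triple for $\Lambda^-$. The matrices $\frac12J_p\bar J_q$ form an orthonormal basis of the trace-free symmetric $2$-tensors. For a symmetric tensor $h$, possibly with values in $\operatorname{End}E$, let $h^p$ be its component in the span of the three $\frac12J_p\bar J_q$ with this $p$. The vectors $\bar J_q\eta$ are orthogonal and have length $|\eta|$, so the symmetric product of two vectors satisfies $|(\xi\odot\eta)^p|\le\frac12|\xi||\eta|$. Applying this entry by entry, with the Cauchy-Schwarz inequality, gives
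\begin{equation}\label{comp}
|(\xi\odot L)^p|\le\tfrac12|\xi||L|,\qquad |Q^p|\le\tfrac12|L|^2.
\end{equation}

Finally, let $F^p=\frac12(\omega_p)_{ij}F_{ij}$ and $f^2=\sum_p|F^p|^2=|F^+|^2$. We introduce the vector fields
$$
\ell_i=\tr(TL_i),\qquad v_i=\tr(L_iQ_0),\qquad \tau_i=\tr L_i,\qquad \alpha_i=\la A_{ij},L_j\ra.
$$

\subsection{Three identities}

\begin{lemm}\label{lemL}
We have
\begin{align}
\nabla|L|^2&=v+2\alpha+\tau-\tfrac14\ell,\label{gradL}\\
\dv v&=3|L|^2-\tfrac34|U|^2-2f^2+2\la A,Q\ra,\label{divv}\\
16k\Vol(M)&=\int\Big(|S|^2-\tfrac{80}3f^2-\tfrac{16}3|A|^2\Big).\label{reilly}
\end{align}
\end{lemm}

\begin{proof}
The $4$-form $\tr(F\wedge F)=\tr(L\wedge L\wedge L\wedge L)$ vanishes because the trace is cyclic. So $|F^+|=|F^-|$ and $\sum_{i,j}|F_{ij}|^2=4f^2$. Expanding both sides gives $|Q|^2=|Q_0|^2-\frac14\sum_{i,j}|F_{ij}|^2=|Q_0|^2-f^2$.

Now insert $B=A+Q+\frac14(B_0-Q_0)g$ and \eqref{Heq} into
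$$
\nabla_i|L|^2=2\la B_{ij},L_j\ra,\qquad \dv v=\la B_0,Q_0\ra+2\la B,Q\ra.
$$
Since $\la Q_{ij},L_j\ra=v_i$ and $\tr(TQ_0)=|U|^2$, this gives \eqref{gradL} and \eqref{divv}.

With $R_{ijij}$ the sectional curvature, the Ricci identity is
\begin{equation}\label{ricci}
[D_i,D_j]L_\mu=R_{ij\mu\lambda}L_\lambda+[F_{ij},L_\mu].
\end{equation}
Integrating by parts twice, we get $\int|B|^2=\int(|B_0|^2-3|L|^2-4f^2)$. Also $2\int\la B,Q\ra=-\int\la B_0,Q_0\ra$, because $\int\dv v=0$. Therefore
\begin{align*}
\int|A|^2&=\int\Big(|B-Q|^2-\tfrac14|B_0-Q_0|^2\Big)\\
&=\int\Big(\tfrac34|B_0+Q_0|^2-3|L|^2-5f^2\Big).
\end{align*}
By \eqref{Heq}, $|B_0+Q_0|^2=4k-2s+\frac14|S|^2$ and $\int|L|^2=\int(2k-\frac12s)$. This proves \eqref{reilly}.
\end{proof}

Next we use that the columns of $V$ are harmonic. Write $V=\sum\omega_p\otimes V_p$ with $V_p\in E$. The $V_p$ are orthogonal and $|V_p|^2=t_p$. In the same way $Z$ and $U$ are triples $(Z_p)$, $(U_p)$ of elements of $TM\otimes E$. For $\Xi\in TM\otimes E$ we write $\Xi\cdot V_q\in TM$ for the contraction in $E$. The forms are coclosed and $L_i$ is symmetric, so
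\begin{equation}\label{sym}
\sum_pJ_pZ_p=0,\qquad U_p\cdot V_q=U_q\cdot V_p.
\end{equation}
Let $P$ be the orthogonal projection onto the triples that satisfy the first equation in \eqref{sym}. With $\kappa=\sum_pJ_pU_p$ we have
$$
(PU)_p=U_p+\tfrac13J_p\kappa,\qquad |PU|^2=|U|^2-\tfrac13|\kappa|^2.
$$
Define $\beta$ by $|U|^2=|\kappa|^2+2\beta$. Given a smooth function $m$ with values in $[1,2)$, put
$$
Z'=Z-(1+m)PU,\qquad \zeta=\sum_pZ'_p\cdot V_p,
$$
$$
c=\tfrac23(2m-1),\qquad K=\tfrac23(2-m)(2m-1).
$$

\begin{lemm}\label{lemV}
We have
\begin{equation}\label{bochner}
\begin{split}
\dv\big(\nabla s-2(m-1)\ell\big)={}&-4\la W,S\ra+m|S|^2+4(2-m)s+2|Z'|^2\\
&+K|\kappa|^2-4(m^2-m+1)\beta-2\nabla m\cdot\ell,
\end{split}
\end{equation}
and
\begin{equation}\label{bounds}
\nabla s=2\zeta+c\,\ell,\qquad|\ell|\le\sqrt s\,|\kappa|,\qquad|\zeta|\le\sqrt{\tfrac23s}\,|Z'|,\qquad|\beta|\le\sqrt\sigma f.
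\end{equation}
\end{lemm}

\begin{proof}
The Weitzenb\"ock formula is $\Delta V=4V-2WV$. We also have $\Delta H^{-1}=(4Q_0-2B_0)H^{-1}$, and $\tr(TB_0)=2s-\frac12|S|^2-|U|^2$ by \eqref{Heq}. Differentiating $s=\tr(H^{-1}G)$ and $\ell$, we find
\begin{align*}
\Delta s&=-4\la W,S\ra+4s+|S|^2+2|Z|^2-8\la Z,U\ra+6|U|^2,\\
\dv\ell&=2s-\tfrac12|S|^2-3|U|^2+2\la Z,U\ra.
\end{align*}
In $\Delta s-2(m-1)\dv\ell$ the terms containing $Z$ or $U$ are
$$
2|Z|^2-4(1+m)\la Z,U\ra+6m|U|^2=2|Z'|^2-2(1+m)^2|PU|^2+6m|U|^2,
$$
because $PZ=Z$. Substituting $|U|^2=|\kappa|^2+2\beta$ gives \eqref{bochner}.

By \eqref{sym}, $\ell=\sum_pU_p\cdot V_p=-\sum_qJ_q\kappa\cdot V_q$. This gives the bound for $\ell$. It also gives $\sum_p(PU)_p\cdot V_p=\frac23\ell$, and hence $\nabla s=2\sum_p(Z_p-U_p)\cdot V_p=2\zeta+c\ell$. For a unit vector $\xi$ we have $\xi\cdot\zeta=\la Z',P(\xi\otimes V)\ra$ and $|P(\xi\otimes V)|^2=\frac23s$, which bounds $\zeta$.

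Finally, $\beta=-\sum_{p<q}\la J_pU_p,J_qU_q\ra$. If $r$ is the third index, then
$$
\la J_pU_p,J_qU_q\ra=\pm\la V_p,(J_r)_{ij}L_iL_jV_q\ra=\mp\sqrt2\,\la V_p,F^rV_q\ra.
$$
Since $F^r$ is skew, this is at most $\sqrt{t_pt_q}\,|F^r|$ in absolute value. So $|\beta|\le\sqrt\sigma f$.
\end{proof}

The third identity is of Codazzi type. Define
$$
\Sigma_{ij\mu\nu}=\tfrac12\sum_{p,q}S^\circ_{pq}(J_p)_{ij}(J_q)_{\mu\nu},\qquad\Psi_i=\Sigma_{ij\mu\nu}\la A_{j\mu},L_\nu\ra.
$$
The tensor $\Sigma$ is globally defined, trace-free, and skew in each pair of indices.

\begin{lemm}\label{lemC}
We have $|\Psi|\le s|A||L|/\sqrt6$ and
\begin{equation}\label{codazzi}
\dv\Psi=\tfrac12\la W,S\ra|L|^2+\sum_pd_p\Big(\tfrac32|F^p|^2-|A^p|^2-2\la A^p,Q^p\ra\Big)+\mathcal E,
\end{equation}
where
$$
|\mathcal E|\le\tfrac12\sqrt s\,|A||L|\Big(\tfrac{5-m}3|\kappa|+|Z'|\Big).
$$
\end{lemm}

\begin{proof}
For symmetric tensors $h,h'$ put $\Sigma(h,h')=\Sigma_{ij\mu\nu}\la h_{j\mu},h'_{i\nu}\ra$. The $J_p$ anticommute, they commute with the $\bar J_q$, and $\sum d_p=0$. Hence
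$$
\Sigma(h,h')=\tfrac12\sum_pd_p\la J_phJ_p,h'\ra=-\sum_pd_p\la h^p,h'^p\ra.
$$
Since $\xi\cdot\Psi=\Sigma(A,\xi\odot L)$ and $|S^\circ|\le\sqrt{2/3}\,s$, the bound for $\Psi$ follows from \eqref{comp}.

The expression $\tr(L_jL_\mu L_\nu)$ is totally symmetric, so $\Psi_i=\Sigma_{ij\mu\nu}\la B_{j\mu},L_\nu\ra$. For the same reason $B$ may be replaced by $A$ in the term where $\Sigma$ is differentiated. Thus
$$
\dv\Psi=\tfrac12\Sigma_{ij\mu\nu}\la[D_i,D_j]L_\mu,L_\nu\ra+\Sigma(B,B)+\mathcal E,
$$
$$
\mathcal E=(\nabla_i\Sigma_{ij\mu\nu})\la A_{j\mu},L_\nu\ra.
$$
The curvature operator on $\Lambda^+$ is $W+1$. So by \eqref{ricci} the first term equals $\frac12\la W,S\ra|L|^2+2\sum d_p|F^p|^2$. Next,
$$
\Sigma(B,B)=\Sigma(A,A)+2\Sigma(A,Q)+\Sigma(Q,Q).
$$
We have $2\la Q_{j\mu},Q_{i\nu}\ra=\tr(L_iL_jL_\mu L_\nu)+\tr(L_iL_\mu L_jL_\nu)$, and the last trace is symmetric in $i,j$. Therefore
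$$
\Sigma(Q,Q)=\tfrac18\Sigma_{ij\mu\nu}\tr([L_i,L_j][L_\mu,L_\nu])=-\tfrac12\sum_pd_p|F^p|^2.
$$
This proves \eqref{codazzi}.

To estimate $\mathcal E$, put $\eta_q=\sum_pJ_p(\nabla S^\circ)_{pq}$. Then $\mathcal E=-\frac12\la A,\sum_q\eta_q\otimes J_qL\ra$. The $J_qL$ are orthogonal, so $|\mathcal E|\le\frac12|\eta||A||L|$. Since $S^\circ$ is symmetric and trace-free, $\sum_qJ_q\eta_q=0$. So the triple $\eta$ is orthogonal to all triples of the form $(J_q\xi)_q$, and it suffices to compute it modulo these. Using \eqref{sym} and $Z_q=Z'_q+(1+m)(U_q+\frac13J_q\kappa)$, we obtain
\begin{align*}
\eta_q&\equiv\sum_pJ_p\big((Z_p-U_p)\cdot V_q+(Z_q-U_q)\cdot V_p\big)\\
&=-2\kappa\cdot V_q+\sum_pJ_pZ_q\cdot V_p\\
&\equiv\Big(-2+(1+m)\big(1-\tfrac23\big)\Big)\kappa\cdot V_q+\sum_pJ_pZ'_q\cdot V_p.
\end{align*}
Hence $|\eta|\le\sqrt s\,(\frac{5-m}3|\kappa|+|Z'|)$.
\end{proof}

\subsection{The estimate for small $k$}

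\begin{lemm}\label{small}
For $k\ge1$ we have $\int|W|^2\ge\frac3{32}(6.8\sqrt k+1.2)^2\Vol(M)$.
\end{lemm}

\begin{proof}
Take $m$ constant. By \eqref{bounds} and the Cauchy-Schwarz inequality, almost everywhere,
$$
|\nabla\sqrt s|^2\le\Big(\sqrt{\tfrac23}|Z'|+\tfrac{2m-1}3|\kappa|\Big)^2\le\frac{2|Z'|^2+K|\kappa|^2}{2(2-m)}.
$$
Put $I=\int|S|^2$, $I_\sigma=\int\sigma$ and $I_0=16k\Vol(M)$. By \eqref{reilly}, $\int f^2\le\frac3{80}(I-I_0)$. We integrate \eqref{bochner} with $m=1.7$ and apply \eqref{Sob} to $\sqrt s$. Here $4(m^2-m+1)=8.76$ and $8.76\sqrt{3/80}<1.7$, so
\begin{align*}
4\int\la W,S\ra&\ge1.7\Big(I-\sqrt{I_\sigma(I-I_0)}\Big)+1.2\sqrt{I\Vol(M)}\\
&\ge1.7\sqrt{I_0(I-I_\sigma)}+1.2\sqrt{I\Vol(M)}.
\end{align*}
By \eqref{shape}, the left side is at most $4\big(\frac23(I-I_\sigma)\int|W|^2\big)^{1/2}$. In particular $I>I_\sigma$, and we may divide by $\sqrt{I-I_\sigma}$.
\end{proof}

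\subsection{The estimate for large $k$}

The slope in Lemma \ref{small} is $4.335$, and we need more than $4.5$. To gain the difference we let $m$ vary and add weighted multiples of \eqref{divv} and \eqref{codazzi}.

\begin{lemm}\label{large}
For $k\ge1$ we have $\int|W|^2\ge4.56\,k\Vol(M)$.
\end{lemm}

\begin{proof}
For $0<\varepsilon<1$ put
$$
\phi=\frac1{s+\varepsilon+|L|^2},\qquad z=(s+\varepsilon)\phi,\qquad\bz=1-z=|L|^2\phi,
$$
and take $m=1.65+0.12z$. Consider the function
\begin{align*}
\mathcal P={}&3|W|^2+\dv\Big(\nabla s-2(m-1)\ell-\tfrac12z^2v+\phi\Psi\Big)\\
&-\tfrac78\Big(|S|^2-\tfrac{80}3f^2-\tfrac{16}3|A|^2\Big).
\end{align*}
By \eqref{reilly}, $\int\mathcal P=3\int|W|^2-14k\Vol(M)$. So it suffices to show that
\begin{equation}\label{goal}
\mathcal P\ge-0.32\,k-C\varepsilon\quad\text{pointwise},
\end{equation}
with $C$ independent of $\varepsilon$. By \eqref{divv}, \eqref{bochner} and \eqref{codazzi}, we have $\mathcal P=\mathcal P_1+\mathcal P_2+\mathcal P_3$, where
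\begin{align*}
\mathcal P_1={}&4(2-m)s-\tfrac32z^2|L|^2,\\
\mathcal P_2={}&3|W|^2-4\big(1-\tfrac{\bz}8\big)\la W,S\ra+\big(m-\tfrac78\big)|S|^2-b(z)\beta\\
&+\big(\tfrac{70}3+z^2\big)f^2+\tfrac32\phi\sum_pd_p|F^p|^2\\
&+2|A|^2-\sum_p(z^2+2\phi d_p)\la A^p,Q^p\ra,\\
\mathcal P_3={}&\tfrac83|A|^2+2|Z'|^2+\big(K+\tfrac38z^2\big)|\kappa|^2-2\nabla m\cdot\ell-z\nabla z\cdot v\\
&-\phi\sum_pd_p|A^p|^2+\phi\mathcal E+\nabla\phi\cdot\Psi,
\end{align*}
and
$$
b(z)=4(m^2-m+1)-\tfrac34z^2=8.29+1.104z-0.6924z^2.
$$
Since $z^2|L|^2=z\bz(s+\varepsilon)$, we have $\mathcal P_1\ge0.92s-\frac38(s+\varepsilon)\ge-\varepsilon$. We treat the other two terms separately.

\medskip
\noindent\emph{Step 1. $\mathcal P_2\ge-C\varepsilon$.}

Put $u^2=|S|^2-\sigma=\frac32|S^\circ|^2$, so that $s^2=u^2+3\sigma$. Completing the square in $W$ gives
$$
3|W|^2-4\big(1-\tfrac\bz8\big)\la W,S\ra\ge-\tfrac89\big(1-\tfrac\bz8\big)^2u^2.
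$$
Since $\phi d_p\ge-z/3$, the second line of $\mathcal P_2$ is at least $(\frac{70}3+z^2-\frac z2)f^2\ge\frac{93}4f^2$. By \eqref{bounds},
$$
\tfrac{93}4f^2-b(z)\beta\ge-\tfrac1{93}b(z)^2\sigma.
$$
By \eqref{comp} and $\sum d_p=0$, the third line is at least
$$
-\tfrac1{32}|L|^4\big(3z^4+4\phi^2|S^\circ|^2\big)=-\tfrac3{32}z^2\bz^2(s+\varepsilon)^2-\tfrac1{12}\bz^2u^2.
$$
Thus $\mathcal P_2\ge c_0u^2+c_1\sigma-C\varepsilon$, where
\begin{align*}
c_0&=m-\tfrac78-\tfrac89\big(1-\tfrac\bz8\big)^2-\tfrac1{12}\bz^2-\tfrac3{32}z^2\bz^2,\\
c_1&=m-\tfrac78-\tfrac1{93}b(z)^2-\tfrac9{32}z^2\bz^2.
\end{align*}
With $m=1.77-0.12\bz$ we get
$$
c_0\ge0.006+0.102\,\bz-\tfrac7{72}\bz^2-\tfrac3{32}z^2\bz^2\ge\big(\tfrac7{72}-\tfrac3{32}\big)z\bz\ge0.
$$
The function $b$ is positive and concave on $[0,1]$. Its tangent line at $z=\frac13$ gives $b(z)\le8.367+0.643z$. The concave function
$$
0.775+0.12z-\tfrac1{93}(8.367+0.643z)^2
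$$
exceeds $0.022$ at $z=0$ and at $z=1$. Hence $c_1\ge0.022-\frac9{512}>0$.

\medskip
\noindent\emph{Step 2. $\mathcal P_3\ge-0.32\,k$.}

We have
$$
\nabla z=\phi(\bz\nabla s-z\nabla|L|^2),\qquad\nabla\phi=-\phi^2(\nabla s+\nabla|L|^2),
$$
and we expand these by \eqref{gradL} and \eqref{bounds}. Abbreviate $\mathsf a=|A|$, $\mathsf b=|Z'|$, $\mathsf c=|\kappa|$ and $\mathsf d=\sqrt k$. Then
$$
\sqrt\phi\,|\alpha|\le\sqrt\bz\,\mathsf a,\qquad2\sqrt\phi\,|\zeta|\le1.633\sqrt z\,\mathsf b,\qquad\sqrt\phi\,|\ell|\le\sqrt z\,\mathsf c,
$$
$$
\sqrt\phi\,|\tau|\le\sqrt\bz\,\mathsf d,\qquad\phi^{3/2}|\Psi|\le0.4083\,z\sqrt\bz\,\mathsf a.
$$
We shall use
$$
z\bz\le\tfrac14,\qquad z^{3/2}\bz^{1/2}\le0.325,\qquad z\sqrt\bz\le0.385,\qquad\bz\sqrt z\le0.385.
$$
Note also that $c=\frac{23}{15}+0.16z<1.7$ and that
\begin{equation}\label{Kbound}
K+\tfrac38z^2\ge0.536-0.128z+0.355z^2\ge0.52.
\end{equation}

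The terms of $\mathcal P_3$ that contain $v$ add up to $z^2\phi|v|^2+z\phi\,v\cdot\Theta\ge-\frac14\phi|\Theta|^2$, where
$$
\Theta=z(2\alpha+\tau)-2\bz\zeta-\big(\tfrac z4+\bz c-0.24\big)\ell-z^{-1}\phi\Psi.
$$
Here $0\le\frac z4+\bz c-0.24\le1.3-1.12z$. On $[0,1]$ we have $\sqrt z\,(1.3-1.12z)\le0.54$ and $\sqrt\bz\,(2z+0.41)\le1.02$. Therefore
\begin{equation}\label{e1}
\begin{split}
\tfrac14\phi|\Theta|^2&\le\tfrac14(1.02\,\mathsf a+0.63\,\mathsf b+0.54\,\mathsf c+0.385\,\mathsf d)^2\\
&\le\mathsf a^2+\mathsf b^2+0.17\,\mathsf c^2+0.2\,\mathsf d^2.
\end{split}
\end{equation}
The last step is the Cauchy-Schwarz inequality, since
$$
1.02^2+0.63^2+0.54^2/0.17+0.385^2/0.2<4.
$$

The part of $2\nabla m\cdot\ell$ that does not contain $v$ is at most
\begin{equation}\label{e2}
\begin{split}
&0.24\Big(1.633z\bz\,\mathsf{bc}+\big(1.7z\bz+\tfrac14z^2\big)\mathsf c^2+z^{3/2}\bz^{1/2}(2\mathsf a+\mathsf d)\mathsf c\Big)\\
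&\qquad\le0.1\,\mathsf{bc}+0.12\,\mathsf c^2+0.156\,\mathsf{ac}+0.08\,\mathsf{cd}.
\end{split}
\end{equation}
The term $\phi\sum d_p|A^p|^2$ and the part of $-\nabla\phi\cdot\Psi$ that does not contain $v$ are together at most
\begin{equation}\label{e3}
\begin{split}
&\tfrac23z\,\mathsf a^2+0.4083\,z\sqrt\bz\,\mathsf a\Big(\sqrt\bz\,(2\mathsf a+\mathsf d)+\sqrt z\,(1.633\,\mathsf b+1.45\,\mathsf c)\Big)\\
&\qquad\le0.68\,\mathsf a^2+0.11\,\mathsf{ad}+0.22\,\mathsf{ab}+0.194\,\mathsf{ac}.
\end{split}
\end{equation}
By Lemma \ref{lemC},
\begin{equation}\label{e4}
\phi|\mathcal E|\le\tfrac12\sqrt{z\bz}\,\mathsf a\,(1.12\,\mathsf c+\mathsf b)\le0.28\,\mathsf{ac}+0.25\,\mathsf{ab}.
\end{equation}
The mixed terms in \eqref{e2}--\eqref{e4} satisfy
\begin{align*}
0.63\,\mathsf{ac}&\le0.65\,\mathsf a^2+0.16\,\mathsf c^2,&0.47\,\mathsf{ab}&\le0.12\,\mathsf a^2+0.5\,\mathsf b^2,\\
0.11\,\mathsf{ad}&\le0.06\,\mathsf a^2+0.06\,\mathsf d^2,&0.1\,\mathsf{bc}&\le0.13\,\mathsf b^2+0.02\,\mathsf c^2,\\
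0.08\,\mathsf{cd}&\le0.03\,\mathsf c^2+0.06\,\mathsf d^2.
\end{align*}
So the sum of \eqref{e1}--\eqref{e4} is at most $2.51\,\mathsf a^2+1.63\,\mathsf b^2+0.5\,\mathsf c^2+0.32\,\mathsf d^2$. In view of \eqref{Kbound}, this proves Step 2.

\medskip
Thus \eqref{goal} holds. Integrating and letting $\varepsilon\to0$ gives $3\int|W|^2\ge13.68\,k\Vol(M)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
We have
$$
\tfrac3{32}(6.8\sqrt k+1.2)^2-\tfrac32(3k+1)=(\sqrt k-1)(1.365-0.165\sqrt k).
$$
This is positive for $2\le k\le68$, so Lemma \ref{small} covers that range. For $k>25$ we have $4.56k>\frac32(3k+1)$, and Lemma \ref{large} applies.
\end{proof}

\section{The curvature estimate}\label{sec:curv}

\begin{proof}[Proof of Proposition \ref{links}]
By Bishop's inequality the universal cover has volume at most $\Vol(\Sp^4)<2\Vol(M)$. So $M$ is simply connected. Orient it so that $k=b^+\le b^-$. The hypothesis says that $\pi^2\le\frac9{16}\Vol(M)$, so \eqref{GB} gives
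\begin{equation}\label{upper}
\int|W^+|^2\le\tfrac32(3k+1)\Vol(M)-2\pi^2(b^--k).
\end{equation}
By Proposition \ref{energy}, $k\le1$.

If $k=0$, then \eqref{upper} and Lemma \ref{gap} force $W^+\equiv0$. So $M$ is $\Sp^4$ or $\CP^2$.

If $k=1$, then $W^+\not\equiv0$ by the Weitzenb\"ock formula. Now \eqref{upper} and Lemma \ref{gap} give $b^-=1$ and $\nabla W^+=0$. Since $b^+=b^-$, we may reverse the orientation and get $\nabla W^-=0$ too. Thus $M$ is a simply connected compact symmetric space with $b^+=b^-=1$, that is, $M=\Sp^2\times\Sp^2$.
\end{proof}

We now rule out singular cones. The slicing argument that excludes $\CP^2$ goes back to Cheeger-Colding-Tian \cite{CCT}.

\begin{lemm}\label{cones}
Let $n\ge5$ and let $\R^j\times C(N)\in\mathcal L(n,\theta)$, where $C(N)$ is a metric cone. This space is isometric to $\R^n$ in each of the following cases:
\begin{enumerate}
\item $j\ge n-4$ and $\theta>1/2$;
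\item $j\ge n-5$ and $\theta>2/3$.
\end{enumerate}
\end{lemm}

\begin{proof}
We argue by downward induction on $j$. For $j\ge n-3$ the claim follows from (iii) of Section \ref{sub:limits}. Let $j\le n-4$, and assume the claim for $j+1$. We may assume that $N$ is connected, since otherwise $C(N)$ contains a line and splits.

At points outside $\R^j\times\{o\}$, where $o$ is the vertex, every tangent cone splits off $\R^{j+1}$ and so is Euclidean. By (ii) the convergence is smooth there. So $N$ is a closed smooth manifold of dimension $d=n-j-1$, with $\Ric=(d-1)g_N$ and $\Vol(N)\ge\theta\Vol(\Sp^d)$.

If $d=3$, then $N=\Sp^3/\Gamma$ with $|\Gamma|\le1/\theta<2$. So $N=\Sp^3$.

If $d=4$ and $\theta>2/3$, then $N$ is $\Sp^4$ or $\CP^2$ by Proposition \ref{links}, because $\Sp^2\times\Sp^2$ has volume ratio exactly $2/3$. It remains to exclude $\CP^2$. Let $X_i$ be the approximating manifolds, and let $(t,r)$ be the $\R^j$-coordinate and the radial function of the limit. A neighborhood of $\{|t|\le1,\ r=1\}$ embeds in $X_i$ for large $i$. On a large ball of $X_i$ choose smooth functions $(t_i,r_i)$ that approximate $(t,r)$ uniformly and agree with $(t,r)$ on a smaller such neighborhood. For a regular value $t_0$ of $t_i$ with $|t_0|<1/2$, the set $\{t_i=t_0,\ r_i\le1\}$ is a compact $5$-manifold with boundary $N$. (When $j=0$ there is no $t_i$, and we take $\{r_i\le1\}$.) So the Euler characteristic of $N$ is even, and $N=\Sp^4$.
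\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\theta=\min\{1,Y_0^2/(384\pi^2)\}>2/3$. By Lemma \ref{LQS}, every manifold in the statement satisfies \eqref{ratio} at all scales.

Suppose that the curvature bound fails. The curvature of each conformally compact metric is bounded. So there are $(X_i,g_i^+)$ and points $p_i$ with
$$
K_i=|Rm[g_i^+]|(p_i)\ge\tfrac12\sup|Rm[g_i^+]|\to\infty.
$$
The metrics $K_ig_i^+$ have bounded curvature and still satisfy \eqref{ratio}. By \cite{CGT} their injectivity radii are bounded below. A subsequence therefore converges smoothly to a complete Ricci-flat manifold $(X_\infty,g_\infty,p_\infty)\in\mathcal L(5,\theta)$ with $|Rm|(p_\infty)=1$.

By Lemma \ref{cones}(2) with $j=0$, the tangent cones at infinity of $X_\infty$ are $\R^5$. So its asymptotic volume ratio is $1$, and $X_\infty$ is flat by the equality case of the Bishop-Gromov inequality. This is a contradiction.

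The injectivity radius bound now follows from \eqref{ratio} and \cite{CGT}. Precompactness follows from the interior estimates for the Einstein equation.
\end{proof}

\section{Sharpness of the threshold}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{sharp}]
For $\lambda\ge0$ consider on $\R^3\times\Sp^2$ the metric
$$
g_\lambda=dt^2+a(t)^2g_{\Sp^2}+b(t)^2g_{\Sp^2},\qquad\Ric=-4\lambda g_\lambda,
$$
with $a(0)=b'(0)=0$ and $a'(0)=b(0)=1$. It exists near $t=0$, is smooth there, and depends continuously on $\lambda$ (see \cite{Bo,EW}). Put $y=a^2b^2$ and $u=\log(a/b)$. The equations on the two spheres become
\begin{equation}\label{ode}
y''=16\lambda y+4\sqrt y\cosh u,\qquad(yu')'=-2\sqrt y\sinh u.
\end{equation}
In particular $y'>0$ for $t>0$. The scale invariant quantity
$$
e=\tfrac12\sqrt y\,u'^2+2(\cosh u-1)
$$
satisfies $e'=-\frac34y^{-1/2}y'u'^2\le0$. So $u$ is bounded for $t\ge1$, and the solution exists for all $t>0$.

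\medskip
\noindent\emph{Step 1. For $\lambda=0$ we have $e(t)\to0$ as $t\to\infty$.}

By \eqref{ode}, $y''$ is comparable to $\sqrt y$ for large $t$. So $y$ is comparable to $t^4$ and $y'$ to $t^3$. The rescalings $(T^{-4}y(Tt),u(Tt))$ therefore subconverge, as $T\to\infty$, to a solution on $(0,\infty)$ for which $y'>0$ and $e$ is the constant $e(\infty)$. For this solution $u'=0$. Then $u=0$ by \eqref{ode}, and $e(\infty)=0$.

\medskip
\noindent\emph{Step 2. For $\lambda>0$ the metric $g^+=\lambda g_\lambda$ is CCE.}

After this rescaling, \eqref{ode} holds with $\lambda=1$. The first equation gives $y\ge ce^{4t}$ for large $t$, and then $y=y_0e^{4t}+O(e^{2t})$ with $y_0>0$. The second gives $u'=O(e^{-2t})$, so $u$ has a limit $u_\infty$. Put $x=e^{-t}$. Substituting these expansions back into \eqref{ode} shows that $xa$ and $xb$ have the form $c_0+c_2x^2+O(x^4|\log x|)$ with $c_0>0$. By the equations, the expansions may be differentiated. So $x^2g^+$ is $C^3$ up to $x=0$. The conformal infinity is a product of two round spheres whose radii have ratio $e^{u_\infty}$.

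\medskip
Now let $\lambda\to0$. By Step 1, continuous dependence and the monotonicity of $e$, we have $u_\infty\to0$. By B\"ohm-Wang-Ziller \cite[Theorem C]{BWZ}, metrics of constant scalar curvature near a non-spherical Einstein metric are Yamabe minimizers. So for small $\lambda$ the conformal infinity has Yamabe constant
$$
(2e^{u_\infty}+2e^{-u_\infty})\cdot4\pi=16\pi\cosh u_\infty\ge16\pi.
$$
On the other hand, $\{0\}\times\Sp^2$ is totally geodesic and has curvature $1/\lambda$ in the metric $g^+$.
\end{proof}

\section{Betti numbers in dimensions 5 and 6}\label{sec:betti}

We use Gromov's method \cite{Gr}, as presented in \cite{Ch}. The content of a ball is
$$
c(x,r)=\operatorname{rank}\big(H_*(B(x,r))\to H_*(B(x,5r))\big).
$$
Suppose that a set $\Omega$ is covered by $N$ balls $B(y_l,\rho)$ with $y_l\in\Omega$. Gromov's covering lemma states that the image of $H_*(\Omega)$ in the homology of the $10^{n+2}\rho$-neighborhood of $\Omega$ has rank at most
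$$
C(n,N)\max\{c(y_l,10^h\rho):\ 1\le l\le N,\ 0\le h\le n+1\}.
$$
When $\Omega$ is a ball of bounded radius $R$, volume comparison bounds $N$ in terms of $R/\rho$.

\begin{proof}[Proof of Theorem \ref{betti}]
Call a sequence of balls $B(x_i,r_i)$, in manifolds as in the theorem, \emph{bad} if $r_i\to0$ and $c(x_i,r_i)\to\infty$. If the theorem fails, the covering lemma and a diagonal argument give a bad sequence. After passing to a subsequence, the spaces $(X_i,r_i^{-2}g_i,x_i)$ converge to a limit in $\mathcal L(n,\theta)$.

Let $\theta^*$ be the supremum of the asymptotic volume ratios of such limits, over all bad sequences. By another diagonal argument it is attained. Call a bad sequence \emph{extremal} if its limit has asymptotic volume ratio $\theta^*$.

\medskip
\noindent\emph{Step 1. The limit of an extremal sequence is a cone whose vertex $y$ is its only singular point, and $d(x_\infty,y)\le1$.}

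By the covering lemma there is a bad sequence $B(y_i,\rho_i)$ with $y_i\in B(x_i,r_i)$ and $\rho_i/r_i\to0$. We may assume that $y_i\to y$. By volume comparison, the limit of this new sequence has asymptotic volume ratio at least the volume density at $y$. So this density is at most $\theta^*$. It is also at least the asymptotic volume ratio $\theta^*$ of the original limit. By (i) of Section \ref{sub:limits}, that limit is a cone with vertex $y$.

The tangent cones at its other points split off a line. They are Euclidean by Lemma \ref{cones}, case (1) if $n=5$ and case (2) if $n=6$. If $y$ were regular too, the convergence would be smooth with limit $\R^n$, and $c(x_i,r_i)=1$ for large $i$. So $y$ is singular.

\medskip
\noindent\emph{Step 2. A contradiction.}

Fix an extremal sequence. Let $z_i$ be a point where $|Rm|$ is largest on $\overline B(x_i,2r_i)$. By Step 1, $r_i^2|Rm|(z_i)\to\infty$ and $z_i\to y$. In particular
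$$
B(x_i,r_i)\subset B(z_i,3r_i)\subset B(x_i,5r_i)
$$
for large $i$. So $B(z_i,3r_i)$ is not contractible, and the distance function from $z_i$ has a critical point other than $z_i$ in $\overline B(z_i,3r_i)$. Let $s_i$ be the largest distance from $z_i$ to such a point.

Away from $y$ the convergence is smooth, and each point of the cone is joined to $y$ by a unique minimizing segment. Hence, for fixed $\delta>0$ and large $i$, the minimizing directions toward $z_i$ at any point with $\delta r_i\le d(z_i,\cdot)\le3r_i$ are close to one another. Such a point is not critical. It follows that $s_i/r_i\to0$.

By the isotopy lemma, the inclusions $B(z_i,2s_i)\subset B(z_i,10s_i)\subset B(z_i,3r_i)$ are homotopy equivalences. Therefore
$$
c(z_i,2s_i)=\dim H_*(B(z_i,3r_i))\ge c(x_i,r_i)\to\infty.
$$
So $B(z_i,2s_i)$ is a bad sequence. By volume comparison, a subsequence of it is extremal. By Step 1 its limit is a cone with a single singular point $y'$.

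The curvature, measured at scale $s_i$, is unbounded near $y'$. By the choice of $z_i$ it is then unbounded at $z_i$, so $z_i\to y'$ at this scale. The argument above now shows that, for large $i$, there is no critical point at distance $s_i$ from $z_i$. This contradicts the definition of $s_i$.
\end{proof}

\end{document}
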